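\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\underline D}
\newcommand{\nm}{\nabla_{\mathcal M}}
\newcommand{\Km}{K_{\max}}

\begin{document}
\title{A DeTurck trick for parametric mean curvature flow that does not break down: global existence, mesh quality and error analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The DeTurck reparametrization of Elliott and Fritz turns mean curvature flow of a closed surface into a strictly parabolic system whose tangential velocity is meant to keep the mesh regular. The available error analysis assumes that this system has a smooth solution. We show that the assumption can fail for every value of the parameter, even for a conformal initial parametrization. We then prove that a weighted DeTurck system has a smooth solution for as long as the flow itself is smooth, for every genus, initial parametrization and parameter. Its dilatation obeys an explicit differential inequality. For spheres this shows how to choose the parameter so that the dilatation stays bounded up to the singular time. For finite elements of order $k\ge2$ we deduce an optimal $H^1$--error estimate and a bound for the aspect ratios of the triangles. The underlying result is a global existence theorem for a heat flow of diffeomorphisms between arbitrary closed surfaces, previously known for flat tori.
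\end{abstract}

\section{Introduction}\label{sec:1}

Consider closed, connected, embedded surfaces $\Gamma(t)\subset\R^3$ which move according to
\begin{equation}\label{eq:mcf}
V=H\quad\mbox{on }\Gamma(t),\qquad \Gamma(0)=\Gamma_0,
\end{equation}
where $V$ is the velocity in the direction of the unit normal $\nu$ and $H=k_1+k_2$ is the sum of the principal curvatures. Let $[0,T_{\max})$ be the maximal interval on which the solution is smooth. A parametric method computes a map $x(\cdot,t):\M\to\Gamma(t)$ on a fixed reference surface $\M$. Its mesh is the image of a triangulation of $\M$. The shape of the triangles is therefore governed by the \emph{dilatation} $K=s_1/s_2$, where $s_1\ge s_2$ are the singular values of $dx$.

In Dziuk's method \cite{Dz90} the velocity of $x$ is normal. Error bounds for surfaces were obtained in \cite{Li21,BL24} for elements of higher order, and earlier by Kov\'acs, Li and Lubich \cite{KLL19} for an extended system. Since normal motion distorts the mesh, several tangential velocities have been proposed. For the method of Barrett, Garcke and N\"urnberg \cite{BGN08}, convergence of an isoparametric version of degree $k\ge6$ is proved in \cite{Li26}. Other methods solve an elliptic problem in order to minimize the deformation rate \cite{HL22,HLT26} or to obtain a harmonic or conformal parametrization \cite{DL24,Du26}.

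Elliott and Fritz \cite{EF17} use the trick of DeTurck \cite{DeT83}, which leads to local, strictly parabolic equations for $x$ alone. One of their two systems is
\begin{equation}\label{eq:EF}
x_t=H\nu+\frac1\alpha P\Delta_{\M}x,\qquad P=I_3-\nu\otimes\nu,\quad\alpha>0.
\end{equation}
Deckelnick and Styles \cite{DS26} prove an optimal $H^1$--error bound for a discretization of \eqref{eq:EF} with elements of order $k\ge2$, assuming that \eqref{eq:EF} has a smooth solution consisting of embeddings. The computations in both papers show good meshes which improve as $\alpha$ decreases. This leaves two basic questions. Does the reparametrized flow exist as long as \eqref{eq:mcf} is smooth? And can one prove that a DeTurck reparametrization controls the mesh?

We show that the answer to the first question is negative for \eqref{eq:EF}, and that both answers are positive for
\begin{equation}\label{eq:new}
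x_t=H\nu+\frac1{\alpha W}\,P\operatorname{tr}_g\nabla^2_{\M}x,\qquad W=\frac14\Bigl(\frac1{s_1}+\frac1{s_2}\Bigr)^2.
\end{equation}
Here $g$ is the metric induced by $x$. If $W$ is replaced by $1$, then \eqref{eq:new} is the other system of \cite{EF17}. Our main result, Theorem \ref{thm:main}, says that \eqref{eq:new} has a smooth solution on all of $[0,T_{\max})$ for arbitrary $\M$, $\alpha$ and initial parametrization. When $\M$ is the unit sphere, the largest dilatation satisfies
\[
\frac{d}{dt}\log\Km\le\max_{\Gamma(t)}|k_1^2-k_2^2|-\frac4\alpha\,\frac{\Km-1}{\Km+1}.
\]
Thus for small $\alpha$ any initial parametrization is improved at an exponential rate until $K=1+O(\alpha)$. An explicit time--dependent choice of $\alpha$ keeps $K$ bounded all the way to a neck pinch.

The weight $W$ is not new. Up to a constant factor, Andrews and Carapetis \cite{AC16} divided the harmonic map heat flow by $W$ and proved that the resulting flow between \emph{flat tori} preserves diffeomorphisms, exists globally and converges. For curved surfaces, Carapetis \cite{Car17} proved regularity under the hypothesis of two--sided bounds for the singular values, and left these bounds open. We obtain them for all closed surfaces and for time--dependent metrics. The main new ingredient is a differential inequality for the dilatation in which the curvature of the evolving surface does not appear. It is a parabolic relative of the Bochner formulae of Schoen and Yau \cite{SY78}. The use of the rotation angle of the differential to gain regularity is taken from \cite{AC16}. As a by--product, the flow yields the theorems of Smale \cite{Sm59} and Earle and Eells \cite{EE69} on diffeomorphism groups of surfaces.

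Section \ref{sec:2} contains notation and the basic inequalities. In Section \ref{sec:3} we discretize \eqref{eq:new} and state the results. Global existence is proved in Section \ref{sec:4}, the error and mesh bounds in Section \ref{sec:5}, and the breakdown of \eqref{eq:EF} in Section \ref{sec:6}.

\section{Preliminaries}\label{sec:2}

Let $\M\subset\R^3$ be a smooth closed connected surface with unit normal $n$, metric $\mathfrak e$ and Gauss curvature $\kappa$, and put $\kappa_0=\min\kappa$. We write $\D_i$ for the components of the tangential gradient $\nm$ and $\|\cdot\|$ for the norm of $L^2(\M)$. Repeated indices are summed, and $c,C$ are positive constants. For an immersion $x:\M\to\R^3$ let
\[
G_{ij}=\D_ix\cdot\D_jx+n_in_j,\qquad g^{ij}=(G^{-1})_{ij}-n_in_j .
\]
Then $\operatorname{tr}_g\nabla^2_{\M}x=g^{ij}\D_i\D_jx$. The eigenvalues of $G$ are $s_1^2,s_2^2,1$, so that $W=\frac14\bigl(g^{ii}+2(\det G)^{-1/2}\bigr)$ depends smoothly on $\nm x$.

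Let $N$ be a second copy of $\M$, let $\hat x:N\times[0,T_{\max})\to\R^3$ solve $\hat x_t=H\nu$ with $\hat x(\cdot,0)=x(\cdot,0)$, and let $g(t)$ be the metric induced on $N$. Write $\hat x=x\circ u$ with diffeomorphisms $u(\cdot,t):N\to\M$, and let $\tau(u)$ be the tension field of $u:(N,g(t))\to(\M,\mathfrak e)$. Since $\hat x_t=\Delta_g\hat x=H\nu$, the chain rule gives
\begin{equation}\label{eq:split}
x_t=H\nu-dx(u_t),\qquad g^{ij}\D_i\D_jx=H\nu-dx(\tau(u)).
\end{equation}
Hence \eqref{eq:new} is equivalent to $\alpha u_t=W^{-1}\tau(u)$. We allow $\alpha$ to depend on time. After taking $\int_0^t\alpha^{-1}$ as the new time variable, the equation reads
\begin{equation}\label{eq:u}
u_t=W^{-1}\tau(u).
\end{equation}

In the rest of this section and in Section \ref{sec:4}, $(\M,\mathfrak e)$ is any closed connected oriented Riemannian surface, $g(t)$ is any smooth family of metrics on $N$, and $u$ is a smooth solution of \eqref{eq:u} consisting of orientation preserving diffeomorphisms. Split $du=\partial u+\bar\partial u$ into its complex linear and antilinear parts. In terms of their operator norms, the singular values of $du$ are $|\partial u|\pm|\bar\partial u|$. We set
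\[
W=|\partial u|^2,\quad \psi=\log|\partial u|,\quad r=\frac{|\bar\partial u|}{|\partial u|},\quad K=\frac{1+r}{1-r},\quad F=-\log(1-r^2),
\]
in agreement with the earlier meaning of $W$ and $K$. Note that \eqref{eq:u} depends only on the conformal class of $g(t)$. Let $\gamma(t)$ be the maximum over $N$ of half the difference of the eigenvalues of $g^{-1}g_t$. For mean curvature flow, in the original time variable,
\begin{equation}\label{eq:gamma}
\gamma(t)=\max_{\Gamma(t)}|H||k_1-k_2|=\max_{\Gamma(t)}|k_1^2-k_2^2|.
\end{equation}

We also need the argument of $\partial u$. Suppose that $I(z,p,t):T_p\M\to(T_zN,g(t))$ is an orientation preserving isometry which depends smoothly on $(z,p,t)$ near a compact set containing the graph of $u$. Then $I\circ\partial u$ is multiplication by a complex number $e^{\psi+i\theta}$, and this defines $\theta$ modulo $2\pi$. Finally, let
\[
\Box=\partial_t-W^{-1}\Delta_{g(t)}.
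\]

\begin{lem}\label{lem:key}
With $\kappa$ evaluated at $u$, and with $C$ depending only on the metrics and, in \eqref{eq:theta}, on $I$, we have
\begin{gather}
\Box F\le-\tfrac14|u_t|^2-4\kappa r^2+\gamma r,\label{eq:F}\\
\bigl|\Box\psi+\tfrac14|u_t|^2\bigr|\le C(1+W^{-1}),\label{eq:psi}\\
|\Box\theta|\le C(1+W^{-1}),\qquad W|u_t|^2\le C\bigl(|\nabla\psi|^2+|\nabla\theta|^2+1+W\bigr).\label{eq:theta}
\end{gather}
\end{lem}

This is proved in the appendix. If $\phi(z,p)$ is smooth and $f(z,t)=\phi(z,u(z,t))$, the terms containing $u_t$ and $\tau(u)$ cancel in $\Box f$. For an orthonormal frame $e_1,e_2$ we are left with
\begin{equation}\label{eq:chain}
-W\,\Box f=\Delta_z\phi+2\nabla_z\nabla_p\phi\,(e_i,du\,e_i)+\nabla_p^2\phi\,(du\,e_i,du\,e_i).
\end{equation}

A change of variables shows that $E=\frac12\int_N|du|^2=\frac12\int_{\M}(K+K^{-1})$. For fixed $u$, the variation of the metric changes $\log K$ at a rate of at most $\gamma$. Therefore
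\begin{equation}\label{eq:energy}
\frac{dE}{dt}+\int_NW|u_t|^2\le\gamma E.
\end{equation}
The inverse $y=u^{-1}$ satisfies $y_t=-dy(u_t)$, and the same change of variables gives
\begin{equation}\label{eq:y}
\int_{\M}|dy|^2=\int_N(K+K^{-1}),\qquad \int_{\M}|y_t|\le2|N|^{1/2}\Bigl(\int_NW|u_t|^2\Bigr)^{1/2}.
\end{equation}

Besides $L^p$ and Schauder theory we use three classical facts.

\medskip\noindent{\bf (T1)} (Krylov--Safonov, see \cite[Chapter VII]{Lie96}.) Let $c\le W\le C$. A bounded function $v$ with $|\Box v|\le C$ satisfies an interior H\"older estimate. Moreover, suppose that $v\ge0$ and $\Box v\ge-C$ in a small cylinder $Q_\rho=B_\rho\times(t_0-\rho^2,t_0]$, and that $v\ge M$ on half of $B_{\rho/2}\times(t_0-\frac34\rho^2,t_0-\frac12\rho^2)$ in measure. Then $v\ge cM-C\rho^2$ in $Q_{\rho/4}$.

\smallskip\noindent{\bf (T2)} (Courant--Lebesgue.) Let $v$ be a diffeomorphism of closed surfaces with $\int|dv|^2\le C$. For small $\delta$, each point is the centre of a disc $B$ with radius in $(\delta,\sqrt\delta)$ such that $v(\partial B)$ has length at most $C|\log\delta|^{-1/2}$. Hence either $v(B)$ or its complement is a disc of diameter at most $C|\log\delta|^{-1/2}$.

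\smallskip\noindent{\bf (T3)} (See \cite[II.5]{LV73}.) A sequence of orientation preserving diffeomorphisms of the sphere with $\max K\to1$ has a subsequence which converges either uniformly to a conformal diffeomorphism, or to a constant away from one point.

\section{Weak formulation and finite element approximation}\label{sec:3}

By \eqref{eq:split}, the system \eqref{eq:new} can be written as
\[
Bx_t=g^{ij}\D_i\D_jx,\qquad B=\nu\otimes\nu+\alpha WP,
\]
where $B$ is symmetric and positive definite. For a Lipschitz matrix field $m=(m^{ij})$ put
\[
b(m;v,\chi)=\int_{\M}\D_jv\cdot\bigl(\D_i(m^{ij}\chi)-(\nm\cdot n)\,n_im^{ij}\chi\bigr)\,do.
\]
For smooth $v$, integration by parts gives
\begin{equation}\label{eq:ibp}
b(m;v,\chi)=-\int_{\M}m^{ij}\D_i\D_jv\cdot\chi\,do.
\end{equation}
With $q=(g^{ij})$ we thus obtain the weak formulation
\begin{equation}\label{eq:weak}
\int_{\M}Bx_t\cdot\chi\,do+b(q;x,\chi)=0\qquad\forall\chi\in H^1(\M)^3.
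\end{equation}

We use the finite element spaces of \cite[Section 5.1]{DS26}. Let $\M_h$ be a polyhedral approximation of $\M$ by shape regular, quasiuniform triangles of size $h$ with vertices on $\M$, on which the closest point projection onto $\M$ is bijective. Let $S_h^k$ be the space of continuous piecewise polynomials of degree $k$, lifted to $\M$ by this projection, and let $I_h$ be the Lagrange interpolation operator. For smooth $v$ and $\chi_h\in S^k_h$ one has (see \cite{Dem09})
\begin{gather}
\|v-I_hv\|_{L^\infty}+h\|\nm(v-I_hv)\|_{L^\infty}\le Ch^{k+1}\|v\|_{W^{k+1,\infty}},\label{eq:interp}\\
\|\nm\chi_h\|\le Ch^{-1}\|\chi_h\|,\qquad\|\nm\chi_h\|_{L^\infty}\le Ch^{-1}\|\nm\chi_h\|.\label{eq:inv}
\end{gather}
Let $Q_h$ be the $L^2$--projection onto $S_h^k$, and let $B_h,q_h$ be the matrices $B,q$ formed with $x_h$. The semidiscrete problem is to find $x_h(\cdot,t)\in(S_h^k)^3$ with $x_h(\cdot,0)=I_hx_0$ and
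\begin{equation}\label{eq:disc}
\int_{\M}B_hx_{h,t}\cdot\chi_h\,do+b(Q_hq_h;x_h,\chi_h)=0\qquad\forall\chi_h\in(S^k_h)^3.
\end{equation}

Our main result concerns the continuous problem. We write $\Km(t)=\max_{\M}K(\cdot,t)$ and $r_{\max}=(\Km-1)/(\Km+1)$, and $\gamma$ is given by \eqref{eq:gamma}.

\begin{thm}\label{thm:main}
Let $x_0:\M\to\Gamma_0$ be any smooth diffeomorphism and let $\alpha$ be any smooth positive function on $[0,T_{\max})$. Then \eqref{eq:new} has a unique smooth solution on $\M\times[0,T_{\max})$ with $x(\cdot,0)=x_0$, and each $x(\cdot,t)$ is a diffeomorphism onto $\Gamma(t)$. For almost every $t$,
\begin{equation}\label{eq:K}
\frac d{dt}\log\Km\le\gamma-\frac{4\kappa_0}\alpha\,\frac{\Km-1}{\Km+1},\qquad \frac d{dt}\log\int_{\M}(K+K^{-1})\,do\le\gamma.
\end{equation}
In particular, if $\M$ is the unit sphere, $0<\bar r<1$ and $\alpha(t)\gamma(t)\le4\bar r$ for all $t$, then
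\begin{equation}\label{eq:rule}
r_{\max}(t)\le\bar r+\bigl(r_{\max}(0)-\bar r\bigr)_+\exp\Bigl(-2\bigl(1-r_{\max}(0)^2\bigr)\int_0^t\frac{ds}{\alpha(s)}\Bigr),\qquad 0\le t<T_{\max}.
\end{equation}
\end{thm}

Mesh quality is measured in \cite{EF17,DS26} by the ratio $\sigma$ of the diameter of a triangle to its inradius. For a triangle $\tilde T$ of $\M_h$, let $\tilde T(t)$ be the flat triangle spanned by the images of its vertices under $x_h(\cdot,t)$.

\begin{thm}\label{thm:error}
In the setting of Theorem \ref{thm:main}, let $k\ge2$ and $T<T_{\max}$. There are $h_0,C>0$ such that for $h\le h_0$ the problem \eqref{eq:disc} has a unique solution on $[0,T]$, and
\begin{gather}
\max_{0\le t\le T}\|(x_h-x)(t)\|_{H^1}^2+\int_0^T\|x_{h,t}-x_t\|^2dt\le Ch^{2k},\label{eq:err}\\
\sigma(\tilde T(t))\le\bigl(\Km(t)+Ch\bigr)\,\sigma(\tilde T)\qquad\mbox{for all }\tilde T\mbox{ and all }t\le T.\label{eq:mesh}
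\end{gather}
\end{thm}

The constants $h_0$ and $C$ depend on the data, including $T$ and $\alpha$. The bounds \eqref{eq:K} and \eqref{eq:rule} concern the shape of the triangles and not their size. The last result shows that Theorem \ref{thm:main} has no counterpart for \eqref{eq:EF}.

\begin{thm}\label{thm:fail}
Let $\M$ be the unit sphere and let $\alpha>0$ be any constant. There are a smooth embedded sphere $\Gamma_0$, a conformal diffeomorphism $x_0:\M\to\Gamma_0$ and a time $T<T_{\max}$ such that \eqref{eq:EF} has no smooth solution on $[0,T]$ which starts at $x_0$ and consists of immersions.
\end{thm}

\section{Analysis of the reparametrization}\label{sec:4}

\subsection{Global existence}

\begin{thm}\label{thm:u}
Let $g(t)$, $0\le t\le T$, be a smooth family of metrics on $N$, and let $u_0:N\to\M$ be an orientation preserving diffeomorphism. Then \eqref{eq:u} has a unique smooth solution on $[0,T]$ with initial value $u_0$. It consists of diffeomorphisms, and $\frac d{dt}\log\Km\le\gamma-4\kappa_0r_{\max}$ almost everywhere.
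\end{thm}

\begin{proof}
Equation \eqref{eq:u} is a quasilinear parabolic system with scalar principal symbol. It is uniquely solvable for a short time, and the solution remains a diffeomorphism for a short time. It therefore suffices to show that a solution by diffeomorphisms on $[0,T_*)$, $T_*\le T$, converges smoothly to a diffeomorphism as $t\to T_*$.

\medskip\noindent\emph{Step 1: upper bounds for $K$ and $W$.} The function $\Km$ is locally Lipschitz. Consider a time $t>0$ at which it is differentiable. If $\Km(t)=1$, its derivative vanishes. Otherwise the derivative equals $K_t$ at a maximum point. There $\Delta F\le0$ and $F_t=r\,\partial_t\log K$, so \eqref{eq:F} gives the asserted inequality. As $r<1$, it follows that $K$ and $F$ are bounded on $[0,T_*)$.

By \eqref{eq:psi} we have $\Box\psi\le C$ wherever $\psi\ge0$. The maximum principle gives $W\le C$, so the maps $u(\cdot,t)$ are uniformly Lipschitz.

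\medskip\noindent\emph{Step 2: the inverses converge uniformly.} By Step 1 and \eqref{eq:y}, the maps $y(\cdot,t)$ have bounded energy. Apply (T2) to them. The second alternative is impossible for small $\delta$, since the Lipschitz map $u$ would take a set of small diameter onto $\M\setminus B$. Hence the maps $y(\cdot,t)$ are equicontinuous. By \eqref{eq:energy} and \eqref{eq:y} they converge in $L^1$ as $t\to T_*$, and therefore uniformly.

\medskip\noindent\emph{Step 3: a lower bound for $W$.} Let $d$ be the distance of $g(T_*)$. Choose $\rho_0>0$ so small that $d^2(z,z')$ is smooth and $\frac12\Delta_zd^2(z,z')\ge1$ with respect to $g(t)$, whenever $d(z,z')\le2\rho_0$ and $|t-T_*|\le\rho_0$. By Step 2 there is $t_1\in(T_*-\rho_0,T_*)$ such that $y_1=y(\cdot,t_1)$ satisfies $d(y(\cdot,t),y_1)\le\rho_0$ for $t\ge t_1$. Put
\begin{equation}\label{eq:f}
f(z,t)=\tfrac12d^2\bigl(z,y_1(u(z,t))\bigr).
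\end{equation}
The map $y_1$ is fixed and smooth, and $|du|^2\le4W$. Hence \eqref{eq:chain} yields
\[
\Box f\le-W^{-1}+CW^{-1/2}+C\le-\tfrac12W^{-1}+C.
\]
When \eqref{eq:F} and \eqref{eq:psi} are combined, the terms $\frac14|u_t|^2$ cancel:
\begin{equation}\label{eq:Fpsi}
\Box(F-\psi)\le C_1(1+W^{-1}).
\end{equation}
Thus $\Box(F-\psi+2C_1f)\le C$ for $t\ge t_1$. Since $F,f\ge0$, the maximum principle bounds $-\psi$ from above. So $c\le W\le C$, and $\Box$ is uniformly parabolic.

\medskip\noindent\emph{Step 4: H\"older continuity of $W$.} For $d(z,y_1(p))\le2\rho_0$, let $\Pi$ be the parallel transport of $g(T_*)$ along the short geodesic from $y_1(p)$ to $z$. Let $I(z,p,t)$ be the isometric factor in the polar decomposition of $\Pi\,dy_1(p):T_p\M\to(T_zN,g(t))$. At time $t_1$ the map $I\,du$ is symmetric and positive definite, so $\theta=0$ modulo $2\pi$. Hence $\theta$ lifts to a real function on $N\times[t_1,T_*)$. By \eqref{eq:theta}, $|\Box\theta|\le C$, so $\theta$ is bounded. Fix $t_2\in(t_1,T_*)$. By (T1), $\theta$ is uniformly H\"older continuous for $t\ge t_2$, with some exponent $\beta\in(0,1)$.

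Take a small cylinder $Q_\rho$ in this region, and let $\tilde\theta$ be $\theta$ minus its value at one point of $Q_\rho$. Then $\tilde\theta^2\le C\rho^{2\beta}$, and by \eqref{eq:psi} and \eqref{eq:theta},
\[
-C\bigl(1+|\nabla\psi|^2+|\nabla\theta|^2\bigr)\le\Box\psi\le C,\qquad\Box(\tilde\theta^2)\le C-c|\nabla\theta|^2.
\]
Let $\psi_-$ and $\psi_+$ be the infimum and supremum of $\psi$ on $Q_\rho$, and set
\[
v_1=\psi_+-\psi,\qquad v_2=1-e^{-\lambda(\psi-\psi_-)}+\Lambda\bigl(\sup\nolimits_{Q_\rho}\tilde\theta^2-\tilde\theta^2\bigr).
\]
Both functions are nonnegative, and $\Box v_1\ge-C$. If first $\lambda$ and then $\Lambda$ is chosen large, independently of $Q_\rho$, then also
\[
\Box v_2=\lambda e^{-\lambda(\psi-\psi_-)}\bigl(\Box\psi+\lambda W^{-1}|\nabla\psi|^2\bigr)-\Lambda\Box(\tilde\theta^2)\ge-C.
\]
As $\psi$ is bounded, $c(\psi-\psi_-)\le v_2\le C(\psi-\psi_-)+C\rho^{2\beta}$. One of the functions $\psi_+-\psi$ and $\psi-\psi_-$ is at least $\frac12(\psi_+-\psi_-)$ on half of the earlier cylinder in (T1). Applying (T1) to $v_1$ or $v_2$ accordingly, we obtain
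\[
\operatorname{osc}_{Q_{\rho/4}}\psi\le(1-c)\operatorname{osc}_{Q_\rho}\psi+C\rho^{2\beta}.
\]
Iteration shows that $\psi$, and hence $W$, is uniformly H\"older continuous up to $T_*$.

\medskip\noindent\emph{Step 5: conclusion.} Embed $\M$ isometrically in a Euclidean space, with second fundamental form $\mathrm{II}$. Then $\Box u=-W^{-1}\operatorname{tr}_g\mathrm{II}(du,du)$ is bounded, and $\Box$ has H\"older continuous coefficients. By $L^p$ theory $du$ is H\"older continuous. Repeated application of the Schauder estimates bounds all derivatives of $u$ up to $T_*$. The Jacobian $W(1-r^2)$ is bounded from below. So the limit is a local diffeomorphism of degree one, that is, a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:u} with $u_0=\mathrm{id}$ on each compact subinterval of $[0,T_{\max})$, after the change of time in Section \ref{sec:2}, and put $x=\hat x\circ u^{-1}$. Every solution of \eqref{eq:new} is a reparametrization of $\hat x$, so $x$ is unique. Returning to the original time gives \eqref{eq:K}, the second inequality coming from \eqref{eq:energy}. If $\kappa_0=1$ and $\alpha\gamma\le4\bar r$, the first inequality implies $r_{\max}'\le2\alpha^{-1}(1-r_{\max}^2)(\bar r-r_{\max})$, and \eqref{eq:rule} follows.
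\end{proof}

The law \eqref{eq:mcf} entered only through \eqref{eq:gamma}. Theorem \ref{thm:main} therefore holds for every smooth motion of closed surfaces, for example surface diffusion or Willmore flow, with $V\nu$ in place of $H\nu$ and $\gamma=\max|V||k_1-k_2|$.

\subsection{Long time behaviour on a stationary surface}

The next result describes the parametrization towards which \eqref{eq:u} relaxes. It is not used in the later sections. Flat tori are covered by \cite{AC16}.

\begin{thm}\label{thm:long}
Let $g$ be independent of time. Suppose that $\kappa>0$, or that the genus is at least two and $\mathfrak e$ is arbitrary. Then $u(\cdot,t)$ converges smoothly to a harmonic diffeomorphism $u_\infty$ as $t\to\infty$, and $u_\infty$ is conformal if $\kappa>0$. The map $(u_0,t)\mapsto u(\cdot,t)$ is continuous in the smooth topology for $t\in[0,\infty]$.
\end{thm}

Taking $(N,g)=(\M,\mathfrak e)$, we obtain a deformation retraction of $\mathrm{Diff}^+(S^2)$ onto the M\"obius group, and a contraction of the identity component of the diffeomorphism group in genus at least two. This recovers the results of \cite{Sm59,EE69}. In the second case the proof also recovers the existence of harmonic diffeomorphisms, due to Jost and Schoen \cite{JS82}.

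\begin{proof}
Let $u^j$ be solutions whose initial values converge smoothly to $u_0$, and let $t_j\to\infty$. On bounded time intervals $u^j\to u$ smoothly. It suffices to find $u_\infty$, depending only on $u_0$, such that $u^j(t_j)\to u_\infty$ smoothly. We first prove uniform convergence.

\medskip\noindent\emph{The case $\kappa>0$.} By Theorem \ref{thm:u}, $r_{\max}\le Ce^{-ct}$, and so $0\le E-|\M|\le Ce^{-ct}$. Summing over unit time intervals in \eqref{eq:energy} and \eqref{eq:y}, we find
\begin{equation}\label{eq:tail}
\int_t^\infty\!\!\int_{\M}|y_t|\le C|N|^{1/2}e^{-ct}.
\end{equation}
The constants are uniform in $j$ and do not change under a conformal change of $g$. Fix three points of $\M$. For large $t_1$, let $v:N\to\M$ be the conformal diffeomorphism for which $v\circ y(t_1)$ fixes these points. By (T3), $v\circ y(t_1)$ is close to the identity. Using \eqref{eq:tail} with $g=v^*\mathfrak e$, we see that $y(t)$ converges in $L^1$ to a map $y_\infty$ which is not constant. By \eqref{eq:tail} again, $y^j(t_j)\to y_\infty$ in $L^1$. Now (T3) shows that $y_\infty$ is a conformal diffeomorphism and that the convergence is uniform. Hence $u^j(t_j)\to u_\infty=y_\infty^{-1}$ uniformly.

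\medskip\noindent\emph{Genus at least two.} The complement of a disc is not a disc, so the maps $u^j(t)$ and $u(t)$ are equicontinuous by \eqref{eq:energy} and (T2).

Let $v$ be a harmonic map which is a uniform limit of such maps. We claim that $v$ is a diffeomorphism. It has degree one, and its Jacobian is nonnegative by weak continuity of Jacobians. Further, $\partial v$ is a nontrivial holomorphic section of a line bundle of degree zero, and so it has no zeros. Thus $r\le1$, and formula \eqref{eq:ell} with $a=b=0$ gives $\Delta\log r=2\kappa W(1-r^2)$ where $r>0$. By the strong maximum principle either $r\equiv1$ or $r<1$. The degree excludes the first case, which proves the claim.

Since $\int_N|\tau(u)|\le E^{1/2}(\int_NW|u_t|^2)^{1/2}$, there are times $t_i'\to\infty$ such that $u_i=u(t_i')$ converges uniformly to some $u_\infty$ and $\tau(u_i)\to0$ in $L^1$. In the embedding of Step 5, $\Delta u_i$ is bounded in $L^1$, whence $\int|\nabla(u_i-u_l)|^2\le C\|u_i-u_l\|_{L^\infty}$. So $u_i\to u_\infty$ in $H^1$. It follows that $u_\infty$ is harmonic, hence a diffeomorphism, and that $E(u(t))\downarrow E(u_\infty)$.

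By a theorem of Coron and H\'elein \cite{CH89}, a harmonic diffeomorphism in genus at least two minimizes the energy in its homotopy class and is the only harmonic diffeomorphism in that class. Monotonicity of the energy gives $\limsup E(u^j(t_j))\le E(u_\infty)$. Every uniform limit point of $u^j(t_j)$ is thus a minimizer, hence a harmonic diffeomorphism, and hence equal to $u_\infty$.

\medskip\noindent\emph{Smooth convergence.} Define $f$, $\Pi$ and $I$ as in Steps 3 and 4, with $y_1=u_\infty^{-1}$ and with $u^j$ in place of $u$. By what we have shown, $f$ is as small as we please for $t\ge t_1$ and $j\ge j_1$, if $t_1$ and $j_1$ are large.

The angle $\theta$ again has a real lift. To see this, take simple closed curves generating the homology of $N$. The image of each under $y_1\circ u^j(t)$ is a simple closed curve homotopic to it within an annular neighbourhood. By Hopf's Umlaufsatz the two curves have the same rotation number in the annulus. Since $r<1$, the map $I\,du^j$ turns each vector by an angle within $\pi/2$ of $\theta$, and the polar factor relating $I$ to $\Pi\,dy_1$ turns it by less than $\pi/2$. So $\theta$ has degree zero along each of these curves.

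Let $Z=\Pi\,dy_1\,du^j$. By \eqref{eq:chain},
\[
W\Box f\le-|Z-\mathrm{Id}|^2+C\sqrt f\,(1+W).
\]
If $Z$ is close to the identity, then $F$ and $|\psi|$ are bounded in terms of $u_\infty$, and $\cos\theta>0$. So on the set $\mathcal B$ where $F+|\psi|$ exceeds a suitable constant or $\cos\theta\le0$, we have $|Z-\mathrm{Id}|^2\ge c(1+W)$. Hence $\Box f\le-c(1+W^{-1})$ on $\mathcal B$.

Let $v$ be one of $F,\psi,F-\psi,\theta,-\theta$. By Lemma \ref{lem:key} and \eqref{eq:Fpsi}, $\Box v\le C(1+W^{-1})$. Fix $\Lambda$ with $\Box(v+\Lambda f)<0$ on $\mathcal B$, and increase $t_1,j_1$ so that $\Lambda f\le1$. Let $L$ be a large odd multiple of $\pi$ which exceeds $v+\Lambda f$ at time $t_1$ for all $j\ge j_1$. Every point where $v+\Lambda f=L$ belongs to $\mathcal B$. By the maximum principle the value $L$ is never reached.

Thus $F$, $|\psi|$ and $|\theta|$ are bounded uniformly in $t$ and $j$. The remaining estimates of Steps 4 and 5 are local in time, and they bound all derivatives of $u^j$ uniformly. Uniform convergence therefore implies smooth convergence.
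\end{proof}

\section{Error analysis}\label{sec:5}

We prove Theorem \ref{thm:error} by the two successive energy estimates used in \cite[Section 4]{DS26}. By Theorem \ref{thm:main}, $x$ is a smooth family of embeddings on $[0,T]$. Put
\[
e=x_h-x,\qquad e_h=x_h-I_hx,\qquad\eta=\|\nm e\|+h^k,\qquad\delta=Q_hq_h-q.
\]
For small $h$, \eqref{eq:disc} is a system of ordinary differential equations with a smooth right hand side near $I_hx_0$. Let $T_h\in(0,T]$ be maximal such that the solution exists on $[0,T_h)$ and satisfies
\begin{equation}\label{eq:boot}
\|\nm e(t)\|^2+\int_0^t\|e_t\|^2ds\le h^{2k-1}.
\end{equation}
Since $k\ge2$, we have $\eta\le Ch^{3/2}$ on this interval. By \eqref{eq:interp}, \eqref{eq:inv} and H\"older's inequality,
\begin{equation}\label{eq:einf}
\|\nm e\|_{L^\infty}\le Ch^{-1}\eta\le Ch^{1/2},\qquad\|\nm e\|_{L^3}\le Ch^{-1/3}\eta.
\end{equation}
Hence, for small $h$, the map $x_h$ is uniformly nondegenerate, $B_h$ is uniformly positive definite, and $|B_h-B|+|q_h-q|\le C|\nm e|$. Writing $\delta=Q_h(q_h-I_hq)+(I_hq-q)$, we find
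\begin{equation}\label{eq:delta}
\|\delta\|+h\|\nm\delta\|\le C\eta.
\end{equation}

Let $a(v,\chi)=\int_{\M}g^{ij}\D_jv\cdot\D_i\chi\,do$. This form is symmetric, and $a(v,v)\ge c\|\nm v\|^2$. Subtracting \eqref{eq:weak} from \eqref{eq:disc} gives
\begin{equation}\label{eq:erreq}
\int_{\M}B_he_t\cdot\chi_h\,do+a(e,\chi_h)=R(\chi_h)-b(\delta;e,\chi_h),
\end{equation}
where
\[
R(\chi_h)=\int_{\M}(B-B_h)x_t\cdot\chi_h\,do-b(\delta;x,\chi_h)+a(e,\chi_h)-b(q;e,\chi_h).
\]
The derivatives of $\chi_h$ cancel in the last two terms. Applying \eqref{eq:ibp} to the second term, we obtain $|R(\chi_h)|\le C\eta\|\chi_h\|$. Next,
\[
|b(\delta;e,\chi_h)|\le C\int_{\M}|\nm e|\bigl(|\nm\delta||\chi_h|+|\delta||\nm\chi_h|+|\delta||\chi_h|\bigr)do.
\]
We estimate this in two ways, using \eqref{eq:einf} and \eqref{eq:delta}. The first uses the exponents $3,2,6$ in the first product together with $H^1\subset L^6$. The second takes $\nm e$ in $L^\infty$ and uses \eqref{eq:inv}. The results are
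\begin{equation}\label{eq:nl}
|b(\delta;e,\chi_h)|\le Ch^{-4/3}\eta^2\|\chi_h\|_{H^1}\le Ch^{1/6}\eta\|\chi_h\|_{H^1},\qquad|b(\delta;e,\chi_h)|\le Ch^{-2}\eta^2\|\chi_h\|.
\end{equation}

Choose $\chi_h=e_h$ in \eqref{eq:erreq}. Replacing $B_he_t$ by $Be_{h,t}$ causes an error of at most $C(h^k+h^{1/2}\|e_t\|)\|e_h\|$. Moreover $a(e,e_h)\ge c\eta^2-Ch^{2k}$ and $\|e_h\|_{H^1}\le C(\eta+\|e_h\|)$. The first bound in \eqref{eq:nl} and Young's inequality give, for small $h$,
\[
\frac d{dt}\int_{\M}Be_h\cdot e_h\,do+c\eta^2\le C\bigl(\|e_h\|^2+h^{2k}+h\|e_t\|^2\bigr).
\]
By Gronwall's lemma and \eqref{eq:boot},
\begin{equation}\label{eq:first}
\sup_{t<T_h}\|e_h\|^2+\int_0^{T_h}\eta^2dt\le Ch^{2k}.
\end{equation}

Now choose $\chi_h=e_{h,t}=e_t+(x_t-I_hx_t)$. The second bound in \eqref{eq:nl} yields
\[
c\|e_t\|^2+\frac d{dt}a(e,e)\le C\bigl(1+h^{-4}\eta^2\bigr)\bigl(a(e,e)+h^{2k}\bigr).
\]
By \eqref{eq:first}, the integral of $h^{-4}\eta^2$ is bounded independently of $h$. Gronwall's lemma thus bounds the left hand side of \eqref{eq:boot} by $Ch^{2k}$, which is less than $\frac12h^{2k-1}$ for small $h$. Hence the solution extends to $T_h$, and $T_h=T$. Together with \eqref{eq:first} this proves \eqref{eq:err}.

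Finally, \eqref{eq:einf} now gives $\|\nm e\|_{L^\infty}\le Ch$. If $p,p'$ are vertices of $\tilde T$, then $x_h(p')-x_h(p)=(p'-p)_i\,\D_ix(p)+O(h^2)$. By shape regularity, the affine map from $\tilde T$ to $\tilde T(t)$ has singular values $s_1+O(h)$ and $s_2+O(h)$. It multiplies the diameter by at most the first of these numbers and the inradius by at least the second. This proves \eqref{eq:mesh}.\qed

\section{Breakdown of the unweighted system}\label{sec:6}

To prove Theorem \ref{thm:fail}, we add fine wrinkles to a sphere, in the manner of Kuiper \cite{Kui55}, so that its conformal parametrization is strongly twisted. Mean curvature flow removes the wrinkles almost at once and leaves the twist behind. The tangential diffusion then folds the parametrization. The system \eqref{eq:EF} is invariant, with the same $\alpha$, if $\M$ and $\Gamma(t)$ are dilated by $R$ and time by $R^2$. So it suffices to find an example in which $\M$ is a sphere of large radius $R$.

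\medskip\noindent\emph{Step 1: a twist of the plane.} Fix a smooth function $\beta\ge0$ which is positive exactly on $(1,3)$ and has $\int\beta^2=2\pi$. For $L\in\mathbb N$ define, in polar coordinates,
\begin{equation}\label{eq:twist}
\Phi(\rho,\vartheta)=\Bigl(\rho,\ \vartheta+L\int_0^\rho\beta^2\Bigr).
\end{equation}
This map is the identity outside the annulus $1<\rho<3$. On the annulus it converges weakly to zero as $L\to\infty$. We can therefore fix first a small $t_0\in(0,1)$ and then a large $L$ such that $Y=e^{t_0\Delta/\alpha}\Phi$ satisfies
\begin{equation}\label{eq:Y}
|Y|>\tfrac14\quad\mbox{for }\rho=\tfrac12,\qquad|Y|<\tfrac14\quad\mbox{for }\tfrac32\le\rho\le2.
\end{equation}

\medskip\noindent\emph{Step 2: the initial data.} Let $\M$ be a sphere of radius $R$ which touches the horizontal plane at the origin. In geodesic polar coordinates $\mathfrak e=d\rho^2+l^2d\vartheta^2$, where $l=R\sin(\rho/R)$. Let $\Phi_R:\M\to\M$ be given by \eqref{eq:twist}. Put $\mu=Ll\beta^2$ and $s=\bigl(\frac\mu2+(1+\frac{\mu^2}4)^{1/2}\bigr)^2$. Diagonalizing, we find
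\[
(\Phi_R^{-1})^*\mathfrak e=d\rho^2+(l\,d\vartheta-\mu\,d\rho)^2=s^{-1}\bar g,\qquad\bar g=\mathfrak e+(s^2-1)\,\xi\otimes\xi.
\]
Here $\xi=d\varphi/|d\varphi|$ and $\varphi=\vartheta-\int_1^\rho\sqrt s/l$ near the annulus. Define $w(\rho)\ge0$ by
\[
\frac1{2\pi}\int_0^{2\pi}(1+w^2\cos^2\tau)^{1/2}d\tau=s.
\]
Then $w^2$ is $\mu$ times a smooth positive function of $\mu$. So $w$ is smooth and supported in $[1,3]$. For $j\in\mathbb N$, let $\Gamma_0$ be the image of
\[
X_j(p)=p+\frac{w\sin(j\varphi)}{j|d\varphi|}\,n(p).
\]
The metric induced by $X_j$ is $\mathfrak e+w^2\cos^2(j\varphi)\,\xi\otimes\xi+O(1/j)$.

The function $\zeta(\rho,\tau)=\int_0^\tau\bigl(s^{-1}(1+w^2\cos^2\tau')^{1/2}-1\bigr)d\tau'$ is $2\pi$--periodic in $\tau$. Identifying $\xi$ with a vector field, set
\[
\Psi_j(p)=\exp_p\Bigl(\frac{\zeta(\rho,j\varphi)}{j|d\varphi|}\,\xi\Bigr),\qquad\mbox{so that}\qquad d\Psi_j=\mathrm{Id}+\zeta_\tau\,\xi\otimes\xi+O(1/j).
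\]
For large $j$ this is a diffeomorphism, and it tends uniformly to the identity. Since $s^2(1+\zeta_\tau)^2=1+w^2\cos^2(j\varphi)$, the metric $\Psi_j^*\bar g$ agrees with the one induced by $X_j$ up to $O(1/j)$. Therefore $X_j\circ\Psi_j^{-1}\circ\Phi_R$ has dilatation $1+O(1/j)$.

Let $x_0:\M\to\Gamma_0$ be the conformal diffeomorphism which has the same orientation as this map and agrees with it at three fixed points. By (T3), $x_0\to\Phi_R$ uniformly as $j\to\infty$. Choose $j=j(R)\ge R$ such that $|x_0-\Phi_R|\le1/R$. All constants below are independent of $R$.

\medskip\noindent\emph{Step 3: the mean curvature flow of $\Gamma_0$.} In every ball of radius $cR$ centred on it, $\Gamma_0$ is a graph with slope at most $C$. By the interior estimates of Ecker and Huisken \cite{EH91}, the flow of such a surface is smooth for $t\le cR^2$ and remains locally a graph of bounded slope. Its second fundamental form satisfies $|A|^2+|\nabla A|\le C/t$. In particular $T_{\max}>1$ for large $R$.

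Initially $|A|\le Cj$, and by the maximum principle such a bound persists for $t\le cj^{-2}$. Comparison with concentric spheres shows that $\Gamma(t)$ lies within $C/j$ of a shrinking round sphere for $t\le1$. We interpolate between this bound and the bound $C/t$ for the third derivatives of the graph function, on discs of radius $\sqrt t$. This gives
\[
A_{\max}(t):=\max_{\Gamma(t)}|A|\le C\min\bigl(j,\ j^{-1/3}t^{-2/3}\bigr)+C/R.
\]
Consequently, as $R\to\infty$,
\begin{equation}\label{eq:A}
\int_0^1A_{\max}^2\,dt\le C,\qquad\int_0^1A_{\max}\,dt\to0,\qquad A_{\max}(t_0)\to0.
\end{equation}

\medskip\noindent\emph{Step 4: the limit $R\to\infty$.} Suppose that for all large $R$ the system \eqref{eq:EF} has a smooth solution $x$ by immersions on $[0,1]$. It is a reparametrization of the mean curvature flow, so $x(\cdot,t):\M\to\Gamma(t)$ is a diffeomorphism.

Let $\omega(p)=\exp\bigl(-(1+|p|^2)^{1/2}\bigr)$ and $J(t)=\int_{\M}|\nm x|^2\omega\,do$. As $x_0$ is conformal and $|x_0(p)-p|\le C$, we have $J(0)=2\int_{\Gamma_0}\omega\circ x_0^{-1}\le C$. Write $x_t=H\nu+v$ with $v=\alpha^{-1}P\Delta_{\M}x$. Using $\D_ix\cdot\nu=0$ and $|\nm\omega|\le\omega$, we obtain
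\begin{align*}
\tfrac12J'&=\int_{\M}\bigl(H\,\D_ix\cdot\D_i\nu\,\omega-\alpha|v|^2\omega-v\cdot\D_ix\,\D_i\omega\bigr)do\\
&\le C(1+A_{\max}^2)J-\frac\alpha2\int_{\M}|v|^2\omega\,do.
\end{align*}
By \eqref{eq:A}, the quantities $J(t)$, $\int_0^1\!\int_{\M}|x_t|^2\omega$ and $\int_{\M}|x(t)|^2\omega$ are bounded. Furthermore,
\[
|x_t-\alpha^{-1}\Delta_{\M}x|=|H-\alpha^{-1}\nu\cdot\Delta_{\M}x|\le CA_{\max}(1+|\nm x|^2),
\]
and the right hand side tends to zero in $L^1(\omega\,do\,dt)$.

Identify the part of $\M$ near the origin with a subset of the plane by vertical projection. Along a subsequence, $x$ converges in $C([0,1];L^2_{\rm loc}(\R^2))$ to a solution of $\alpha x_t=\Delta x$ with initial value $(\Phi,0)$ and with $\int|x|^2\omega\le C$. Such solutions are unique. Hence $x(\cdot,t_0)\to(Y,0)$ in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$. By Fatou's lemma there is $\rho_1\in(\frac32,2)$ such that, along a further subsequence, the convergence is uniform on the circle $\partial B_{\rho_1}$.

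For large $R$, the surface $\Gamma(t_0)$ is a graph of small slope over a round sphere, by Step 3. Let $U$ be its part near the origin which lies over the horizontal disc of radius $\frac14$. By \eqref{eq:Y}, the Jordan curve $x(\partial B_{\rho_1},t_0)$ lies in $U$. One component of its complement is contained in $U$, and the other has area at least $R^2$. The set $x(B_{\rho_1},t_0)$ is one of these components, and its area is at most $CJ(t_0)\le C$. So it lies in $U$. In the limit we get $|Y|\le\frac14$ on $B_{\rho_1}$, which contradicts \eqref{eq:Y}. This proves Theorem \ref{thm:fail}.\qed

\appendix
\section{Appendix}

\noindent\emph{Proof of Lemma \ref{lem:key}.} Each of $F,\psi,\theta$ is a smooth function of $(z,t,u,du)$. We first consider its explicit dependence on $t$. For $\psi$ and $\theta$, the explicit time derivative is homogeneous of degree zero in $du$ and continuous on $\{|\bar\partial u|\le|\partial u|,\ du\ne0\}$. It is therefore bounded. For $F$ it is at most $\gamma r$, because $dF=r\,d\log K$. It remains to compute the other terms at a fixed time, with $g$ and $I$ frozen.

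Choose isothermal coordinates, $g=e^{2\varphi}|dz|^2$ and $\mathfrak e=e^{2\lambda}|du|^2$, from atlases with bounds that are uniform in $t$. For $s\in\{z,\bar z,t\}$ the covariant derivative along $u$ is $D_s\xi=\xi_s+2\lambda_uu_s\xi$. With $m=4e^{-2\lambda}|u_z|^{-2}$ we have
\[
\psi=\log|u_z|+\lambda-\varphi,\qquad r=\frac{|u_{\bar z}|}{|u_z|},\qquad\Box=\partial_t-m\partial_z\partial_{\bar z},\qquad u_t=mD_{\bar z}u_z=mD_zu_{\bar z}.
\]
Put $a=D_{\bar z}u_z/u_z$. Where $r>0$, put also $b=D_zu_{\bar z}/u_{\bar z}$ and $\ell=\log r$. Then
\begin{equation}\label{eq:ab}
u_t=\frac{4e^{-2\lambda}}{\overline{u_z}}\,a=\frac{4e^{-2\lambda}}{\overline{u_{\bar z}}}\,r^2b,\qquad m|a|^2=mr^2|b|^2=\tfrac14|u_t|_{\mathfrak e}^2.
\end{equation}
Direct differentiation shows that
\[
D_z\frac{e^{-2\lambda}}{\overline{u_z}}=-\bar a\,\frac{e^{-2\lambda}}{\overline{u_z}},\qquad D_{\bar z}\frac{e^{-2\lambda}}{\overline{u_{\bar z}}}=-\bar b\,\frac{e^{-2\lambda}}{\overline{u_{\bar z}}}.
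\]
Since $D_tu_z=D_zu_t$ and $D_tu_{\bar z}=D_{\bar z}u_t$, it follows that
\begin{equation}\label{eq:Dt}
\frac{D_tu_z}{u_z}=m\bigl(a_z-|a|^2\bigr),\qquad\frac{D_tu_{\bar z}}{u_{\bar z}}=m\bigl(b_{\bar z}-|b|^2+2b\,\ell_{\bar z}\bigr).
\end{equation}
The real parts of the left hand sides are $\psi_t$ and $(\psi+\ell)_t$. From $a=(\log u_z)_{\bar z}+2\lambda_uu_{\bar z}$ and the chain rule for $(\lambda\circ u)_{z\bar z}$ we get the first of the identities
\begin{align*}
\operatorname{Re}a_z&=(\psi+\varphi)_{z\bar z}-\lambda_{u\bar u}\bigl(|u_z|^2-|u_{\bar z}|^2\bigr),\\
\operatorname{Re}b_{\bar z}&=(\psi+\ell+\varphi)_{z\bar z}+\lambda_{u\bar u}\bigl(|u_z|^2-|u_{\bar z}|^2\bigr).
\end{align*}
The second follows by exchanging $z$ and $\bar z$. The Gauss curvatures are $\kappa=-4e^{-2\lambda}\lambda_{u\bar u}$ and $\kappa_g=-4e^{-2\varphi}\varphi_{z\bar z}$. Therefore
\begin{align}
\Box\psi&=-m|a|^2+\kappa(1-r^2)-\kappa_gW^{-1},\label{eq:psiexact}\\
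\Box\ell&=m\bigl(2\operatorname{Re}(b\,\ell_{\bar z})-(1-r^2)|b|^2\bigr)-2\kappa(1-r^2).\label{eq:ell}
\end{align}
Equations \eqref{eq:psiexact} and \eqref{eq:ab} give \eqref{eq:psi}.

As a function of $\ell$, $F$ has the derivatives $F'=2r^2/(1-r^2)$ and $F''=2F'/(1-r^2)$. By \eqref{eq:ell} and Young's inequality,
\[
\Box F=mF'\Bigl(2\operatorname{Re}(b\,\ell_{\bar z})-(1-r^2)|b|^2-\frac{2|\ell_{\bar z}|^2}{1-r^2}\Bigr)-4\kappa r^2\le-mr^2|b|^2-4\kappa r^2.
\]
This proves \eqref{eq:F} where $r>0$, and by continuity on the closure of that set. In the interior of $\{r=0\}$ the map $u$ is holomorphic, so $u_t=0$ and $\Box F=0$ there.

The imaginary part of the first equation in \eqref{eq:Dt}, combined with $u_t=m(u_{z\bar z}+2\lambda_uu_zu_{\bar z})$, gives
\[
\Box\arg u_z=2m\operatorname{Im}\bigl((\lambda_{uu}-2\lambda_u^2)u_zu_{\bar z}\bigr).
\]
This is bounded, since $m|u_zu_{\bar z}|\le4e^{-2\lambda}$. The difference $\theta-\arg u_z$ is a smooth function of $(z,u)$, so \eqref{eq:chain} yields the first bound in \eqref{eq:theta}. Likewise $\log u_z-\psi-i\theta$ is a smooth function of $(z,u)$. Hence $|a|\le C(|\nabla\psi|+|\nabla\theta|+1+\sqrt W)$, and the second bound follows from \eqref{eq:ab}.\qed

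\end{document}
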